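# Thin vortex rings with arbitrary vorticity distribution: uniqueness, quantitative stability and distance to the wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cao, Wan and Zhan constructed thin steady vortex rings of patch type, as energy maximizers, in a pipe, in the whole space, outside a ball, in a ball and in a finite cylinder. In all these domains, and for every nonnegative, bounded, compactly supported vorticity profile, we prove that the thin maximizer is unique up to symmetry. The energy deficit controls the squared $L^1$ distance to it. We determine the size and shape of the core and, when the ring approaches the wall, its asymptotic distance from the wall. Uniqueness in Benjamin's prescribed-impulse problem for thin rings follows, as does orbital stability with a rate.

## 1. Introduction

### 1.1 Setting

Write $x=(r,z)\in\Pi=\{r>0\}$ and $d\nu=r\,dr\,dz$. We consider five meridional domains $D$, each with a background stream function $V$ and a speed parameter $w$.

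| Case | $D$ | $V$ | $w$ |
|---|---|---|---|
| (S) space | $\Pi$ | $r^2/2$ | $w>0$ |
| (P) pipe | $\{0<r<1\}$ | $r^2/2$ | $w\ge0$ |
| (E) exterior of a ball | $\Pi\cap\{\lvert x\rvert>1\}$ | $\frac{r^2}{2}(1-\lvert x\rvert^{-3})$ | $w>0$ |
| (B) ball | $\Pi\cap\{\lvert x\rvert<1\}$ | $0$ | $w=0$ |
| (C) finite cylinder | $(0,1)\times(-h,h)$ | $0$ | $w=0$ |

Let $k(x,x')$ be $2\pi$ times the Dirichlet Green function of $-\operatorname{div}(r^{-1}\nabla)$ in $D$, and put $k\zeta=\int k(\cdot,x')\zeta(x')\,d\nu(x')$.

Fix any bounded, nonnegative, radially nonincreasing function $\omega_0$ on $\mathbb R^2$ with integral $1$ and support $\overline{B(0,a)}$. No continuity is assumed. Put $M=\|\omega_0\|_\infty$ and $L=\log(1/\varepsilon)$. Let $\mathcal R_\varepsilon$ be the set of $\zeta\ge0$ on $D$ with $\int r^2\zeta\,d\nu<\infty$ and
$$\nu\{\varepsilon^2\zeta>t\}=\varepsilon^2|\{\omega_0>t\}|\qquad(t>0).$$
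We maximize
$$\mathcal E(\zeta)=\int \zeta\,k\zeta\,d\nu-wL\int V\zeta\,d\nu$$
over $\mathcal R_\varepsilon$. This is the Kelvin–Benjamin principle for a ring with vorticity $r\zeta\,\mathbf e_\theta$, circulation $1$ and far-field speed $wL/4\pi$.

The function $\Gamma=r-wV$ attains its maximum $\Gamma_*$ over $\overline D$ at a single radius $r_*$:

- in (S), $r_*=1/w$, and in (P), $r_*=\min(1,1/w)$;
- in (E), $r_*=1$ if $w\ge2/3$, and otherwise $r_*>1$ solves $w(2r+r^{-2})=2$;
- in (B) and (C), $r_*=1$.

We speak of the *wall regime* when $(r_*,0)\in\partial D$.

### 1.2 Previous results

The existence theory in rearrangement classes is due to Burton and Badiani–Burton [2, 4], following Benjamin [3].

Cao, Wan and Zhan [8] treated patches in the five domains above. Their problem is the case $\omega_0=2\pi\mathbf 1_{B(0,a)}$, $\varepsilon=\lambda^{-1/2}$, $w=16\pi^2W$, $\zeta=2\pi\zeta_\lambda$. They proved concentration at $r_*$, with core diameter $O(\varepsilon)$ outside the wall regime. In the wall regime they obtained only $\varepsilon^{1+o(1)}$. The same loss occurs for other vorticity functions in Cao–Zhan–Zou [9], where stability is conditional on an unproved strict maximality property. De Valeriola and Van Schaftingen [12] discussed the effect of the wall heuristically.

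The strongest uniqueness and stability results for thin rings that I know concern the whole space and specific vorticity functions. Cao–Qin–Yu–Zhan–Zou [7] treated patches. Cao–Lai–Qin–Zhan–Zou [6] treated $\zeta=\varepsilon^{-2}\psi_+^p$ with $p\ge2$. For general rearrangement classes, [6] proves stability of the *set* of maximizers, which reduces the stability of an individual ring to uniqueness. Abe and Woo [1] recently obtained set stability and thin-core asymptotics for an $L^p$-constrained problem. Hill's vortex is treated by Choi [10].

### 1.3 New results

**Theorem 1.** Fix one of the five cases, a profile $\omega_0$, and a compact interval $I$ of admissible values of $w$. There are $\varepsilon_0,c>0$ such that the following hold for $\varepsilon<\varepsilon_0$ and $w\in I$.

**(i) Uniqueness.** $\mathcal E$ has exactly one maximizer $\zeta_\varepsilon$ in $\mathcal R_\varepsilon$, up to $z$-translation in (S) and (P). After such a translation it is even in $z$. It is a nondecreasing function of $2k\zeta_\varepsilon-wLV$ in $D$, and hence a steady weak solution of the Euler equations.

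**(ii) Coercivity.** Let $\operatorname{dist}(\zeta)$ be the $L^1(\nu)$ distance from $\zeta$ to $\zeta_\varepsilon$, or to the set of its translates in (S) and (P). Then
$$\mathcal E(\zeta_\varepsilon)-\mathcal E(\zeta)\ge c\,\varepsilon^2L^{-2}\operatorname{dist}(\zeta)^2\qquad\text{for all }\zeta\in\mathcal R_\varepsilon .$$

**(iii) Core.** Put $R_\varepsilon^2=\int r^2\zeta_\varepsilon\,d\nu$. As $\varepsilon\to0$, we have $R_\varepsilon=r_*+o(1)$ and
$$\varepsilon^2\zeta_\varepsilon\big((R_\varepsilon,0)+\varepsilon R_\varepsilon^{-1/2}y\big)\to\omega_0(y)\quad\text{in }L^1 .$$
For each $t\in[0,M)$, the set where the left side exceeds $t$ is a Jordan domain whose boundary converges in $C^1$ to the circle $\partial\{\omega_0>t\}$. In particular,
$$\operatorname{diam}\operatorname{supp}\zeta_\varepsilon=(2a+o(1))\,\varepsilon/\sqrt{r_*}.$$

**(iv) Position.** Let $w=w_0+O(1/L)$ with $w_0$ fixed. If $w_0$ is not in the wall regime, then $R_\varepsilon=r_*+O(1/L)$. Otherwise the distance from the core to the wall is $1+o(1)$ times the following quantity.

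| Case | Distance |
|---|---|
| (P), $0\le w_0<1$ | $[(1-w_0)L]^{-1}$ |
| (P), $w_0=1$ | $L^{-1/2}$ |
| (E), $w_0>2/3$ | $[(\tfrac32w_0-1)L]^{-1}$ |
| (E), $w_0=2/3$ | $L^{-1/3}$ |
| (B), (C) | $L^{-1}$ |

**Corollary 2 (Benjamin's problem).** Let $R$ range over a compact subset of $(0,\infty)$ in case (S), or of $(0,1)$ in case (P). For small $\varepsilon$, the kinetic energy has exactly one maximizer, up to translation, among all $\zeta\in\mathcal R_\varepsilon$ with $\int r^2\zeta\,d\nu=R^2$.

**Corollary 3 (orbital stability).** Fix $\varepsilon$ and $w$ as in Theorem 1, and let $\Lambda>0$. Let $\zeta(t)$ be an axisymmetric Euler solution without swirl, with $0\le\zeta(0)\le\Lambda$, which is transported by a $\nu$-preserving flow and conserves $\mathcal E$. If $\tau=\int(1+r^2)|\zeta(0)-\zeta_\varepsilon|\,d\nu\le1$, then
$$\sup_t\operatorname{dist}(\zeta(t))\le C_{\varepsilon,\Lambda}\,\tau^{1/4}.$$

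The two hypotheses on the evolution are the usual conservation laws. They hold, for example, for classical solutions with compactly supported vorticity.

Theorem 1 identifies the rings of [8] and removes the loss in the wall regime. To my knowledge, uniqueness in the presence of walls and the distance laws are new even for patches. Uniqueness for arbitrary profiles and the estimate (ii) are new even in the whole space. Our uniqueness statement concerns maximizers; for their particular vorticity functions, [6, 7] prove uniqueness among all suitably concentrated solutions.

The proof separates the shape of the core from its position. Section 2 proves coercivity in the shape. It treats the superlevel sets one at a time, so it never differentiates the unknown vorticity function. The reduction of a set to an angular density is modelled on quantitative Riesz inequalities [11, 14]; see [15, 18] for coercivity around exactly radial densities. Section 4 confines all near-maximizers, developing the energy method of Turkington [17]. Section 5 proves concavity in the position.

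### 1.4 Standard facts

**(F1)** On a compact planar set, the weak $L^2$ closure of the rearrangement class of a bounded function is convex and weakly compact, and its extreme points are the rearrangements [4, 5]. Hence a maximizing sequence of a strictly convex, weakly sequentially continuous functional has a subsequence converging strongly to a maximizer in the class.

**(F2)** A maximizer $\omega$ of a convex functional over a rearrangement class also maximizes the linearization $\int\psi\omega$. For $0\le t<\|\omega\|_\infty$, put $\mu_t=\operatorname{ess\,inf}_{\{\omega>t\}}\psi$. Then, up to null sets,
$$\{\psi>\mu_t\}\subset\{\omega>t\}\subset\{\psi\ge\mu_t\}.$$
Otherwise, exchanging the values of $\omega$ on two sets of equal measure would increase $\int\psi\omega$.

**(F3)** Put $\ell(y,y')=-\log|y-y'|$ and $J_0(f)=\iint\ell ff$. Among compactly supported rearrangements of $\omega_0$, we have $J_0\le j_0:=J_0(\omega_0)$, with equality only for translates of $\omega_0$. This is the strict Riesz inequality [16, Theorem 3.9].

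## 2. A planar coercivity theorem

Fix $N\ge2a$ and $\mathbb B=\overline{B(0,N)}$. Let $\mathcal R$ be the set of rearrangements of $\omega_0$ supported in $\mathbb B$. Call $\omega$ *centred* if $\int y\,\omega\,dy=0$.

For a symmetric kernel $e$ on $\mathbb B\times\mathbb B$, smooth off the diagonal, put $J_e(f)=\iint(\ell+e)ff$. With $S=\nabla_y+\nabla_{y'}$, call $e$ *$\eta$-small* if
$$|e|+|Se|+|\nabla_ye|+|\nabla_ySe|+|y-y'||\nabla_y^2e|\le\frac{\eta}{|y-y'|},\tag{2.1}$$
$$0\le J_e(f)\le(1+\eta)J_0(f)\quad\text{for bounded $f$ on $\mathbb B$ with }\textstyle\int f=0.\tag{2.2}$$

**Proposition 4.** There are $\eta_0,c,C>0$, depending only on $\omega_0$ and $N$, with the following property. Let $e$ be $\eta$-small with $\eta\le\eta_0$. Suppose $\omega$ maximizes $J_e$ on $\mathcal R$ and is centred. Then
$$J_e(\omega)-J_e(\sigma)\ge c\|\omega-\sigma\|_1^2\qquad\text{for all centred }\sigma\in\mathcal R.\tag{2.3}$$
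Moreover, $\omega$ has total variation at most $C$, and the level sets of $\psi=\int(\ell+e)(\cdot,y')\omega(y')\,dy'$ are null. As $\eta\to0$, $\omega\to\omega_0$ in $L^1$, and the superlevel sets of $\omega$ converge as in Theorem 1(iii).

**Proof.** It suffices to take arbitrary sequences $e_n,\omega_n,\sigma_n$ with $\eta_n\to0$ and prove the assertions along a subsequence. We suppress $n$.

Since $J_e-J_0=O(\eta)$ on $\mathcal R$, (F1) and (F3) give $\omega\to\omega_0$ in $L^1$. We may assume $J_e(\omega)-J_e(\sigma)\to0$, as otherwise (2.3) is immediate along a subsequence. Then $\sigma\to\omega_0$ too.

The potentials $\psi$ converge in $C^1(\mathbb B)$ to the logarithmic potential $\psi_0$ of $\omega_0$, whose radial derivative is negative away from $0$. Let $\bar y$ be a maximum point of $\psi$. Then $\bar y\to0$ and $\nabla\psi(\bar y)=0$. In this proof only, $(r,\theta)$ are polar coordinates about $\bar y$. We put $p=r^2/2$, so that $dy=dp\,d\theta$.

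For $0\le t<M$, let $A_t=\{\omega>t\}$, write $|A_t|=\pi\rho_t^2$, and take $\mu_t$ from (F2). The radii $\rho_t\in(0,a]$ do not depend on $n$, and $\pi\int_0^M\rho_t^2\,dt=1$. Comparison of areas gives $|\mu_t-\psi_0(\rho_t)|\le\|\psi-\psi_0\|_\infty$.

**Step 1: nondegeneracy at all scales.** We claim that
$$cr\le-\partial_r\psi\le|\nabla\psi|\le Cr\quad\text{in }\mathbb B.\tag{2.4}$$

For a disc $B'\subset\mathbb B$ and $K=\ell$ or $K=e$,
$$\nabla_y\int_{B'}K\,dy'=\int_{B'}SK\,dy'-\int_{\partial B'}K\,\mathbf n\,ds .$$
Differentiate once more. On the concentric disc of half the radius, the Hessian of $\int_{B'}K\,dy'$ is bounded by $C$ for $K=\ell$ and by $C\eta$ for $K=e$, independently of the radius.

Let $v_t=\int_{A_t}(\ell+e)\,dy'$. We always have $|\nabla v_t|\le C\rho_t$. If $A_t\supset B(\bar y,\rho_t/16)$, then also $|\nabla^2v_t|\le C$ on $B(\bar y,\rho_t/32)$. Indeed, the disc is covered by the preceding estimate, and the rest of $A_t$ contributes at most $C|A_t|/\rho_t^2$. Thus there is $C_1=C_1(N)$ such that, for every $s>0$,
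$$|\nabla v_t(y)-\nabla v_t(\bar y)|\le C_1\max(r,s)\quad\text{if }\rho_t\le8s\text{ or }A_t\supset B(\bar y,\rho_t/16).\tag{2.5}$$

Fix $\tau>0$ with $(C_1+\pi)\tau\le\pi M/20$, and put $s_0=\rho_{M-\tau}/8$. For large $n$, both $\min(\omega,M-\tau)$ and $\min(\omega_0,M-\tau)$ equal $M-\tau$ on $B(0,4s_0)$, and their difference tends to $0$ in $L^1$. Therefore
$$\nabla^2\int_0^{M-\tau}v_t\,dt=-\pi(M-\tau)\,\mathrm{Id}+o(1)\quad\text{on }\{r\le s_0\}.\tag{2.6}$$
On $\{r\ge s_0\}$, (2.4) follows from $C^1$ convergence.

Now fix a large $n$. For $0<s\le s_0$, consider the statement

$(\mathrm H_s)$: $A_t\supset B(\bar y,\rho_t/16)$ whenever $t>M-\tau$ and $\rho_t>8s$.

It is vacuous for $s=s_0$. If $(\mathrm H_s)$ holds, then (2.5), (2.6) and $\psi=\int_0^Mv_t\,dt$ give
$$|\nabla\psi(y)+\pi M(y-\bar y)|\le\tfrac1{10}\pi M\max(r,s)\qquad(r\le s_0).\tag{2.7}$$
Hence $P=2(\psi(\bar y)-\psi)/(\pi M)$ satisfies $|P-r^2|\le(r^2+s^2)/10$ for $r\le s_0$.

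Let $t>M-\tau$ and $\rho_t\ge s$, and put $\rho=\min(\rho_t,s_0)$. Then $P\le0.4\rho^2$ for $r\le\rho/2$. Also $P\ge0.6\rho^2$ for $r\ge0.9\rho$, where beyond $s_0$ we use radial monotonicity. Since $|A_t|\ge\pi\rho^2$, the set $A_t$ meets $\{r\ge0.9\rho\}$ in positive measure. By (F2), it therefore contains $B(\bar y,\rho/2)\supset B(\bar y,\rho_t/16)$.

So $(\mathrm H_s)$ implies $(\mathrm H_{s/8})$. Thus (2.7) holds for arbitrarily small $s$, which proves (2.4).

By (2.4), the level sets of $\psi$ are null and
$$A_t=\{p<p_t(\theta)\},\qquad c\rho_t^2\le p_t\le C\rho_t^2,\qquad|p_t'|\le Cp_t .$$
The perimeters of the $A_t$ are uniformly bounded, and hence so is the total variation of $\omega$. For fixed $t$, the implicit function theorem gives $\sqrt{2p_t}\to\rho_t$ in $C^1$. Only (2.3) remains to be proved.

**Step 2: a uniform bound for each layer.** Put
$$f=\omega-\sigma=\int_0^Mf_t\,dt,\qquad f_t=\mathbf 1_{A_t}-\mathbf 1_{\{\sigma>t\}}.$$
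Each $f_t$ has integral zero. Define
$$Q_t=\int\psi f_t=\int|\psi-\mu_t||f_t|,\qquad Q=\int_0^MQ_t\,dt,\qquad n_t(\theta)=\int|f_t|\,dp .$$
Then
$$J_e(\omega)-J_e(\sigma)=2Q-J_e(f).\tag{2.8}$$
By (2.4),
$$Q_t\ge c\iint|p-p_t||f_t|\,dp\,d\theta\ge c\|n_t\|_2^2\ge c\|f_t\|_1^2 .\tag{2.9}$$
In particular, $\|f\|_1^2\le CQ$.

The kernel $\ell_+=\log(4N/|y-y'|)$ is positive and positive definite on $\mathbb B$. Write $\|\cdot\|_*$ for its energy norm on signed measures. For measures of total mass zero, $\|\cdot\|_*^2=J_0$. We claim that, uniformly in $t$,
$$\|f_t\|_*^2\le CQ_t.\tag{2.10}$$

Write $\rho=\rho_t$ and $Y=\{p_t/2\le p\le2p_t\}$. By (2.9), $\int_{Y^c}(\rho^2+r^2)|f_t|\le CQ_t$. Since $f_t$ has integral zero, we may compute $J_0(f_t)$ with the kernel $\log(\rho/|y-y'|)$.

The negative part of this kernel contributes at most
$$C\|f_t\|_1\int(1+r^2/\rho^2)|f_t|\le CQ_t,$$
by (2.9) and $\|f_t\|_1\le2\pi\rho^2$. For the positive part, points $y\notin Y$ contribute at most $C\rho^2\int_{Y^c}|f_t|\le CQ_t$. If $y\in Y$, then $|y-y'|\ge c\rho|e^{i\theta}-e^{i\theta'}|$ for all $y'$. By Young's inequality on the circle, these points contribute at most $C\|n_t\|_2^2$. This proves (2.10).

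**Step 3: projection onto circles.** Since $\int\|f_t\|_1dt=\|f\|_1\to0$, we may assume $Q_t\to0$ for almost every $t$.

We construct functions $m_t(\theta)$ of mean zero such that the measures $\bar m_t=m_t\,d\theta$ on the circles $\{r=\rho_t\}$ satisfy
$$\Omega_t\|m_t\|_2^2\le2Q_t,\qquad\|f_t-\bar m_t\|_*=o(\sqrt{Q_t})\ \text{ for a.e. fixed }t.\tag{2.11}$$
Here
$$\Omega_t=-\frac{\psi_0'(\rho_t)}{\rho_t}=\frac{\pi}{\rho_t^2}\int_0^M\min(\rho_t,\rho_s)^2\,ds\in[a^{-2},\pi M].$$

If $Q_t=0$, take $m_t=0$. Otherwise put $\gamma=Q_t^{1/8}+2\max_\theta|\sqrt{2p_t}-\rho_t|$, which tends to $0$. Split $f_t=f^\sharp+f^\flat$, where $f^\sharp$ is the restriction to $\{|r-\rho_t|\le\gamma\}$. By (2.9),
$$\|f^\flat\|_1\le C_tQ_t^{7/8},\qquad\|f^\flat\|_*^2\le C\|f^\flat\|_1\|f^\flat\|_2\le C_tQ_t^{21/16}=o(Q_t).$$

Let $m(\theta)=\int f^\sharp dp$, and let $\bar m$ be the corresponding measure on $\{r=\rho_t\}$. On the annulus, $-\partial_p\psi=\Omega_t+o(1)$. On each ray, $|f^\sharp|\le1$, and the positive and negative parts of $f^\sharp$ lie on opposite sides of $p_t$. Thus $\int|p-p_t||f^\sharp|\,dp\ge m^2/2$, and
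$$\Omega_t\|m\|_2^2\le(2+o(1))Q_t .$$

Let $\hat y$ be the radial projection of $y$ onto the circle. Then $\|f^\sharp-\bar m\|_*^2$ is the integral of $f^\sharp(y)f^\sharp(y')$ against
$$\ell(y,y')-\ell(\hat y,y')-\ell(y,\hat y')+\ell(\hat y,\hat y').$$
Let $W_\gamma(\theta-\theta')$ be the supremum of the absolute value of this kernel over radii in the annulus. As $\gamma\to0$, $W_\gamma\to0$ almost everywhere, with an integrable logarithmic majorant. Hence
$$\|f^\sharp-\bar m\|_*^2\le\|W_\gamma\|_1\|n_t\|_2^2=o(Q_t).$$

Finally, $\int m\,d\theta=-\int f^\flat=o(\sqrt{Q_t})$. Subtract from $m$ its mean, and multiply by the largest factor in $[0,1]$ for which the inequality in (2.11) holds. This factor is $1-o(1)$, so the resulting $m_t$ satisfies (2.11).

The Fourier formula in Step 4 gives $\|\bar m_t\|_*^2\le\pi\|m_t\|_2^2$. Together with (2.10), this shows that $\|f_t-\bar m_t\|_*^2\le CQ_t$ uniformly in $t$ and $n$. By Cauchy–Schwarz in $t$ and dominated convergence, $\bar f=\int_0^M\bar m_t\,dt$ satisfies
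$$\|f-\bar f\|_*=o(\sqrt Q).\tag{2.12}$$

**Step 4: the spectral gap.** Put
$$u_j(t)=\pi^{-1/2}\int m_te^{ij\theta}d\theta,\qquad q(t,s)=\frac{\min(\rho_t,\rho_s)}{\max(\rho_t,\rho_s)}.$$
Then $\|m_t\|_2^2=\sum_{j\ge1}|u_j(t)|^2$, and the Fourier series of the logarithm gives
$$\|\bar f\|_*^2=\sum_{j\ge1}\frac\pi j\iint q^j\operatorname{Re}\big(u_j(t)\overline{u_j(s)}\big)\,dt\,ds .$$
For any $u\in L^2(0,M)$, the inequality $\min(\rho_t,\rho_s)\ge\rho_t\rho_s/a$ gives
$$\begin{aligned}\int\Omega_t|u|^2-\pi\iint q\operatorname{Re}\big(u(t)\overline{u(s)}\big)&=\frac\pi2\iint\min(\rho_t,\rho_s)^2\Big|\frac{u(t)}{\rho_t}-\frac{u(s)}{\rho_s}\Big|^2\\&\ge\frac1{a^2}\Big(\int|u|^2-\pi\Big|\int\rho_tu\Big|^2\Big)\ge0 .\end{aligned}\tag{2.13}$$
Taking $u=|u_j|$ shows that each term of the series with $j\ge2$ is at most $\frac12\int\Omega_t|u_j|^2$.

For $j=1$ we use the centring. Linear functions on $\mathbb B$ are potentials of smooth densities on $\partial\mathbb B$, so the first moment is a bounded functional for $\|\cdot\|_*$. The first moment of $f$ vanishes. Hence (2.12) gives $\int\rho_tu_1\,dt=o(\sqrt Q)$.

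Apply (2.13) to $u_1$ and put $c_0=(2\pi Ma^2)^{-1}\le1/2$. We obtain
$$\|\bar f\|_*^2\le(1-c_0)\int\Omega_t\|m_t\|_2^2\,dt+o(Q)\le(2-2c_0+o(1))Q .$$
By (2.2), (2.8) and (2.12),
$$J_e(\omega)-J_e(\sigma)\ge(2c_0-o(1))Q\ge c\|f\|_1^2.\qquad\blacksquare$$

## 3. The Green function

From now on $(r,z)$ are again meridional coordinates. Write $X=(R,Z)$ and $\delta(x)=\operatorname{dist}(x,\partial D)\le r$.

We have $k=\sqrt{rr'}\,g$, where $g$ is $2\pi$ times the Dirichlet Green function of $-\Delta+3/(4r^2)$. For $D=\Pi$, the classical elliptic-integral formula [13] is $g_\Pi=G(|x-x'|^2/rr')$, where
$$G(s)=\int_0^\pi\frac{\cos\theta\,d\theta}{\sqrt{2-2\cos\theta+s}}=-\tfrac12G_1(s)\log s+G_2(s).$$
Here $G_1,G_2$ are smooth on $[0,\infty)$, with $G_1(0)=1$ and $G_2(0)=\log8-2$.

The difference $\chi=g_\Pi-g$ is smooth on $D\times D$. Thus
$$k=-\alpha(x,x')\log|x-x'|+\beta(x,x'),$$
where $\alpha=\sqrt{rr'}\,G_1$ is smooth on $\Pi\times\Pi$, $\alpha(x,x)=r$, and $\beta$ is smooth on $D\times D$. Define
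$$H(X)=\beta(X,X)=R\big(\log 8R-2-\chi(X,X)\big).$$

**Lemma 5.**

(a) For all $x\ne x'$ in $D$,
$$0<k(x,x')\le r\Big(\log^+\frac{\delta(x)}{|x-x'|}+C\Big).$$

(b) Let $R$ lie in a fixed compact subset of $(0,\infty)$, and put $\delta=\delta(X)$. For $x,x'\in B(X,\delta/8)$,
$$k\ge\sqrt{rr'}\Big(\log\frac\delta{|x-x'|}-C\Big),\qquad\beta=R\log\delta+O(1),\qquad|\nabla^j\beta|\le C_j\delta^{-j}\quad(j\ge1).$$

(c) In (P), $H=H_P(R)$. As $\delta=1-R\to0$, we have $H_P'\sim-\delta^{-1}$ and $H_P''\sim-\delta^{-2}$.

(d) In (E) and (B), near $(1,0)$, the function $H-R\log\big||X|^2-1\big|$ and its derivatives of order at most two are $O(\log(1/\delta))$.

(e) In (C), $H=H_P-\Sigma$, where $\Sigma$ is even in $Z$ and smooth on $[\frac12,1]\times(-h,h)$. On this set $\Sigma_{ZZ}\ge c(1-R)^2$. For $|Z|\le h/2$, also $\Sigma_{RZ}=O(1-R)$.

**Proof.** Let $g^0_{D'}$ be $2\pi$ times the Green function of $-\Delta$ in $D'$. By the maximum principle, $g\le g^0_{D'}$ whenever $D\subset D'$.

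(a) Each $D$ is simply connected. Koebe's one-quarter and growth theorems, applied to a Riemann map centred at $x$, give
$$g\le g_D^0\le\log\big(2+4\delta(x)/|x-x'|\big).$$
This proves (a) for $|x-x'|\le r$, because $\sqrt{rr'}\le r+|x-x'|$. If $|x-x'|>r$, use $g\le g^0_\Pi\le2rr'/|x-x'|^2$ and $r'\le2|x-x'|$.

(b) For a disc $B'\subset D$, domain monotonicity and the resolvent identity give
$$g(x,x')\ge g^0_{B'}(x,x')-C\big(\sup_{B'}r^{-2}\big)\|g^0_{B'}(x,\cdot)\|_2\,\|g^0_{B'}(x',\cdot)\|_2 .\tag{3.1}$$
Take $B'=B(X,\delta/2)$. With the upper bound above, this gives $g=\log(\delta/|x-x'|)+O(1)$ for $x,x'\in B(X,\delta/4)$. Consequently,
$$\hat\chi(\xi,\xi')=\chi(X+\delta\xi,X+\delta\xi')+\log\delta$$
is bounded for $|\xi|,|\xi'|<1/4$. It solves
$$(\Delta_\xi+\Delta_{\xi'})\hat\chi=\tfrac34\delta^2(r^{-2}+r'^{-2})(\hat\chi-\log\delta).$$
Interior elliptic estimates bound all its derivatives on smaller sets. This proves (b).

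(c) Bound $g$ from above using the half-plane $\{r<1\}$. Bound it from below by (3.1), with $B'$ the disc of radius $1/4$ tangent to the wall at $(1,Z)$. The error in (3.1) tends to zero as $x$ approaches $\partial B'$.

After rescaling, both bounds converge to $\log(|\xi-\tilde\xi'|/|\xi-\xi'|)$, where $\tilde\xi'$ is the reflection of $\xi'$ in the line $\xi_1=1$. The derivative bounds on $\hat\chi$ upgrade its pointwise convergence to smooth convergence. Hence
$$H_P(R+\delta\xi_1)=(R+\delta\xi_1)\big(\log\delta+\log(2-2\xi_1)+o(1)\big),$$
with $o(1)$ taken in $C^2$ near $\xi_1=0$. This proves (c).

(d) The operator $r^2\Delta-3/4$ is invariant under inversion in the unit circle, so $\chi(x,x')=g_\Pi(x,x'/|x'|^2)$. Thus $\chi(X,X)=G\big((|X|^2-1)^2/R^2\big)$. Now use the expansion of $G$.

(e) Let $\phi_n$ be the Dirichlet eigenfunctions of $-r(\phi'/r)'=\lambda_n^2\phi$ on $(0,1)$, orthonormal in $L^2(dr/r)$. They are multiples of $r\,\mathrm J_1(\lambda_nr)$, with $\mathrm J_1$ the Bessel function. Separating variables in both Green functions gives
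$$\Sigma(R,Z)=\pi\sum_n\phi_n(R)^2\,\frac{\cosh2\lambda_nZ-e^{-2\lambda_nh}}{\lambda_n\sinh2\lambda_nh}.$$
For $|Z|<h$, the series and its derivatives converge exponentially. Each term is convex in $Z$. The claims follow from $\phi_n(1)=0$, $\phi_1>0$ on $(0,1)$, and $\phi_1'(1)\ne0$. ∎

## 4. Confinement of near-maximizers

Henceforth $\varepsilon$ is small, and constants are independent of $\varepsilon$ and $w\in I$. Put $b(r)=r(1+\log^+r)$ and
$$U(x)=r\log^+\frac{\delta(x)}\varepsilon-wLV(x)=L\Gamma(x)+r\log\max(\delta(x),\varepsilon),\qquad U_*=\sup_DU .$$

**Lemma 6.** Fix $A\ge0$. If $U(x)+Ab(r)\ge U_*-A$, then
$$\Gamma(x)\ge\Gamma_*-C\frac{\log L}L,\qquad r=r_*+o(1),\qquad\delta(x)\ge L^{-2}.$$
In (E) and (B), also $z=o(1)$.

**Proof.** Testing at a point within $1/L$ of $(r_*,0)$ with $\delta\ge1/L$ gives
$$U_*\ge L\Gamma_*-r_*\log L-C.\tag{4.1}$$
We have $U\le L\Gamma+b$. In (S) and (E), $\Gamma\le-cr^2$ for large $r$. Hence $U_*$ is finite, $r$ is bounded, and the first assertion follows.

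Near-maximum points of $\Gamma$ are close to its maximum set. In (E), this uses $\Gamma\le r$, $\Gamma(1,0)=1$, strict monotonicity in $|z|$, and strict concavity of $\Gamma(\cdot,0)$ on $[1,\infty)$. The other cases are immediate.

Finally, (4.1) gives $r\log\max(\delta,\varepsilon)\ge-r_*\log L-C$, so $\delta\ge L^{-2}$. ∎

Let $E_*=\sup_{\mathcal R_\varepsilon}\mathcal E$.

**Lemma 7.** $E_*$ is finite, and there is a constant $N_2$ with the following property. If $\zeta\in\mathcal R_\varepsilon$ has deficit $\mathfrak d=E_*-\mathcal E(\zeta)\le1$, then there is $\zeta'\in\mathcal R_\varepsilon$ with
$$\mathcal E(\zeta')\ge\mathcal E(\zeta),\qquad\|\zeta'-\zeta\|_{L^1(\nu)}\le2\mathfrak d,\qquad\operatorname{supp}\zeta'\subset \overline{B(x_0,N_2\varepsilon)},$$
where $x_0$ satisfies the conclusions of Lemma 6.

**Proof.** Put $d\mu=\zeta\,d\nu$ and $u=k\zeta$. On $B(x,\delta(x))$, the Lebesgue density of the probability measure $\mu$ is at most $2Mr\varepsilon^{-2}$. Therefore
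$$\int_{B(x,\delta(x))}\log^+\frac\varepsilon{|x-x'|}\,d\mu(x')\le C(1+\log^+r).$$
(For $r>1$, split the logarithm at the scale $\varepsilon/\sqrt r$.) Lemma 5(a) now gives
$$u(x)\le r\int\log^+\frac{\delta(x)}{\max(|x-x'|,\varepsilon)}\,d\mu(x')+Cb(r).\tag{4.2}$$
In particular $u-wLV\le U+Cb$, so $E_*<\infty$.

Conversely, place a rearrangement within distance $C\varepsilon$ of a point where $U\ge U_*-1$. Lemmas 5(b) and 6 give $E_*\ge U_*-C$.

Since $\mathcal E(\zeta)=\int(u-wLV)\,d\mu$, some point $x_0=(r_0,z_0)$ satisfies $(u-wLV)(x_0)\ge U_*-C$. Lemma 6 applies to $x_0$. Write $\delta_0=\delta(x_0)$. Comparing (4.2) at $x_0$ with $U(x_0)\le U_*$ yields
$$\int\log^+\frac{\min(|x'-x_0|,\delta_0)}\varepsilon\,d\mu(x')\le C.\tag{4.3}$$
Consequently,
$$\mu\{|x'-x_0|\ge s\varepsilon\}\le C/\log s\qquad(1<s\le\delta_0/\varepsilon).\tag{4.4}$$

The first variation of $\mathcal E$ at $\zeta$ is $\Psi=2u-wLV$. We compare it with $\Psi_0=2r_0\log(\delta_0/\varepsilon)-wLV(x_0)$ in three regions. Fix $N_1$ with $\nu(B(x_0,N_1\varepsilon))\ge2\pi a^2\varepsilon^2$.

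*Region $|x-x_0|\le N_1\varepsilon$.* For all $x'$,
$$k(x,x')\ge r_0\log^+\frac{\delta_0}{\max(|x'-x_0|,\varepsilon)}-C .$$
This follows from Lemma 5(b) when $|x'-x_0|<\delta_0/8$, and from $k>0$ otherwise. By (4.3), $\Psi(x)\ge\Psi_0-C$.

*Region $|x-x_0|=s\varepsilon$ with $4\le s\le\varepsilon^{-1/2}$.* By (4.4), the disc $B(x,s\varepsilon/2)$ has mass at most $C/\log(s/2)$. The integrand in (4.2) is at most $\log(2\delta(x)/(s\varepsilon))$ outside this disc, and at most $\log(s/2)$ larger inside it. Hence
$$u(x)\le r\log\frac{2\delta(x)}{s\varepsilon}+C,\qquad\Psi(x)\le\Psi_0-2r_0\log s+C .$$

*Region $|x-x_0|\ge\sqrt\varepsilon$.* The disc $B(x,\sqrt\varepsilon/2)$ has mass at most $C/L$. The same argument gives $u(x)\le rL/2+Cb(r)$. Thus
$$\Psi(x)\le L\Gamma(x)+Cb(r)\le L\Gamma_*+C.$$
On the other hand, $\Psi_0=U(x_0)+r_0\log(\delta_0/\varepsilon)\ge L\Gamma_*+r_*L/2$.

We can therefore fix $N_2\ge N_1$ so that
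$$\sup_{D\setminus B(x_0,N_2\varepsilon)}\Psi\le\inf_{B(x_0,N_1\varepsilon)}\Psi-1 .$$
Obtain $\zeta'$ by rearranging the part of $\zeta$ outside $B(x_0,N_2\varepsilon)$ into $B(x_0,N_1\varepsilon)\cap\{\zeta=0\}$. There is enough room by the choice of $N_1$. Convexity of $\mathcal E$ gives
$$\mathfrak d\ge\mathcal E(\zeta')-\mathcal E(\zeta)\ge\int\Psi(\zeta'-\zeta)\,d\nu\ge\tfrac12\|\zeta'-\zeta\|_{L^1(\nu)}.\qquad\blacksquare$$

## 5. Separating position and shape

Let
$$\mathcal G=\{X\in D:\ r_*/2<R<2r_*,\ \delta(X)>L^{-3}\}.$$
For $X\in\mathcal G$, define
$$\Phi_X(y)=\Big(\sqrt{R^2+2\varepsilon\sqrt R\,y_1},\ Z+\frac{\varepsilon y_2}{\sqrt R}\Big),\qquad T_X\omega=\varepsilon^{-2}\,\omega\circ\Phi_X^{-1}.$$
In these coordinates $d\nu=\varepsilon^2dy$ exactly, so $T_X\mathcal R\subset\mathcal R_\varepsilon$.

Fix $N\ge2a$ large in terms of $N_2$. Then every $\zeta'$ from Lemma 7 equals $T_X\sigma$ for some $X\in\mathcal G$ and some centred $\sigma\in\mathcal R$: take $R^2=\int r^2\zeta'd\nu$ and $Z=\int z\zeta'd\nu$.

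Define a symmetric kernel $e_X$ by
$$k(\Phi_Xy,\Phi_Xy')-\tfrac{wL}2\big(V(\Phi_Xy)+V(\Phi_Xy')\big)=L\Gamma(X)+H(X)+\tfrac R2\log R+R(\ell+e_X).$$
With $J_X=J_{e_X}$, we then have, for $\omega\in\mathcal R$,
$$\mathcal E(T_X\omega)=F(X)+R\,(J_X(\omega)-j_0),\qquad F=L\Gamma+H+R\big(\tfrac12\log R+j_0\big).\tag{5.1}$$

**Lemma 8.** For $X\in\mathcal G$, the kernel $e_X$ is $C\sqrt\varepsilon$-small, and
$$|\partial_X^je_X|\le C\varepsilon L^9\ell_+\qquad(j=0,1,2).\tag{5.2}$$

**Proof.** Let $r,r'$ be the radial coordinates of $\Phi_Xy,\Phi_Xy'$, and let $\theta=\arg(y-y')$. Then
$$|\Phi_Xy-\Phi_Xy'|^2=\frac{\varepsilon^2}R|y-y'|^2\Big(\frac{4R^2}{(r+r')^2}\cos^2\theta+\sin^2\theta\Big).$$
Insert this into $k=-\alpha\log|x-x'|+\beta$. The map $\Phi_Xy-X$ and its derivatives are $O(\varepsilon)$. By Lemma 5(b), the derivatives of $\beta$ of order at most three are $O(L^9)$. It follows that
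$$e_X=e^{(1)}(X,y,y')\,\ell(y,y')+e^{(2)}(X,y,y',\theta),$$
where $e^{(1)}$ and $e^{(2)}$ are smooth, with $C^2$ norms $O(\varepsilon L^9)$ in all the displayed variables. This gives (5.2). Since $S\ell=S\theta=0$, it also gives (2.1).

To prove (2.2), let $\int f=0$, $v=k(T_Xf)$ and $\phi=v\circ\Phi_X$. Terms of the kernel depending on only one variable drop out, so
$$\int\phi f\,dy=RJ_X(f)=\frac1{2\pi}\int_D\frac{|\nabla v|^2}r\,dx\ge0 .$$
Put $T=\varepsilon^{-1/2}$. On $B_T=B(0,T)$, the differential of $\Phi_X$ is $\varepsilon R^{-1/2}(\mathrm{Id}+O(\sqrt\varepsilon))$. Hence
$$\|\nabla\phi\|_{L^2(B_T)}^2\le(1+C\sqrt\varepsilon)\,2\pi R^2J_X(f).$$

Extend $\phi|_{B_T}$ to the plane by inversion in $\partial B_T$. The extension has equal Dirichlet integrals inside and outside $B_T$. Let $\phi_0$ be the logarithmic potential of $f$, so that $\|\nabla\phi_0\|_2^2=2\pi J_0(f)$. As $\phi_0$ is harmonic and decaying outside $\mathbb B$,
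$$\|\nabla\phi_0\|_{L^2(B_T^c)}\le(N/T)\|\nabla\phi_0\|_2.$$
Therefore
$$2\pi RJ_X(f)=\int_{\mathbb R^2}\nabla\phi_0\cdot\nabla\phi\le(1+C\sqrt\varepsilon)\,2\pi R\sqrt{J_0(f)J_X(f)} .$$
This proves (2.2). ∎

Put $F_*=\sup_{\mathcal G}F$ and $\mathcal K=\{X\in\mathcal G:F(X)\ge F_*-L^{-3}\}$. We use the following *position coordinates*:

- $R$ alone in (S) and (P), where nothing depends on $Z$;
- $(R,Z)$ in (C);
- $(\varrho,\vartheta)$ in (E) and (B), where $X=\varrho(\cos\vartheta,\sin\vartheta)$.

**Lemma 9.** In position coordinates, the convex hull of $\mathcal K$ lies in $\mathcal G$, and $\nabla^2F\le-cL^{-2}\,\mathrm{Id}$ on it.

**Proof.** By Lemma 5(b), $F=U+O(1)$ on $\mathcal G$. Near-maximum points of $U$ lie in $\mathcal G$, so Lemma 6 applies to all points of $\mathcal K$. Arguing along subsequences, we may assume that $w$ converges as $\varepsilon\to0$. In each case below, the bounds obtained on the coordinates pass to the convex hull and place it in $\mathcal G$.

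*The limit of $w$ is not in the wall regime.* Then $\mathcal K$ shrinks to an interior maximum point of the limiting $\Gamma$, and $F/L$ converges to that function in $C^2$ nearby. The maximum is nondegenerate. In (S) and (P), $\Gamma_{rr}=-w$. In (E), at $(r_*,0)$,
$$\Gamma_{rr}=-w(1-r_*^{-3}),\qquad\Gamma_{zz}=-\tfrac32wr_*^{-3},\qquad\Gamma_{rz}=0.$$

In the remaining cases the limit of $w$ is in the wall regime, and $L^{-2}\le\delta=o(1)$ on $\mathcal K$.

*Case (P).* Lemma 5(c) gives $F''=-wL-(1+o(1))\delta^{-2}$.

*Cases (E) and (B).* Here $\delta=|\varrho-1|$ and
$$\Gamma=\varrho\cos\vartheta-\tfrac w2(\varrho^2-\varrho^{-1})\cos^2\vartheta .$$
Since $\Gamma$ is even in $\vartheta$ and $\Gamma_{\vartheta\vartheta}=-1+o(1)$, Lemma 6 gives $\vartheta^2\le C\log L/L$. By Lemma 5(d),
$$F_{\varrho\varrho}=L\Gamma_{\varrho\varrho}-(1+o(1))\delta^{-2},\qquad F_{\vartheta\vartheta}=-(1+o(1))L,$$
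$$|F_{\varrho\vartheta}|\le C|\vartheta|(L+\delta^{-1})+C\log L .$$
In (E), $\Gamma_{\varrho\varrho}=-w(1-\varrho^{-3})\cos^2\vartheta\le-c\delta$. In (B), $\Gamma_{\varrho\varrho}=0$ and $\delta\le C\log L/L$. In both cases,
$$F_{\varrho\varrho}\le-c(\delta^{-2}+L^{2/3}).$$
Hence $F_{\varrho\vartheta}^2=o(F_{\varrho\varrho}F_{\vartheta\vartheta})$, which proves the claim.

*Case (C).* Put $d=1-R$. From $U\le LR+R\log d$ and (4.1), we get $\log(Ld)-Ld\ge-C$ on $\mathcal K$. Thus $c/L\le d\le C/L$. Lemma 5(e) gives $F(R,Z)\le F(R,0)-cL^{-2}Z^2$, so $Z^2\le C/L$ on $\mathcal K$. By Lemma 5(c) and (e),
$$F_{RR}\le-cL^2,\qquad F_{ZZ}\le-cL^{-2},\qquad|F_{RZ}|\le C/L .$$
The mixed term is again negligible. ∎

## 6. Proofs of the main results

### Existence

Apply Lemma 7 to a maximizing sequence. After translations in (S) and (P), the modified sequence is supported in a fixed compact subset of $D$. By (F1), a maximizer $\zeta_\varepsilon$ exists.

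Lemma 7 with $\mathfrak d=0$ shows that $\zeta_\varepsilon=T_{X_\varepsilon}\omega_\varepsilon$, with $X_\varepsilon\in\mathcal G$ and $\omega_\varepsilon\in\mathcal R$ centred. By (5.1), $\omega_\varepsilon$ maximizes $J_{X_\varepsilon}$ on $\mathcal R$. By Lemma 8, Proposition 4 applies to it.

From $J_{X_\varepsilon}(\omega_\varepsilon)\ge J_{X_\varepsilon}(\omega_0)$, (F3) and (5.2), we get $J_0(\omega_\varepsilon)=j_0+O(\varepsilon L^9)$. Hence $\varphi(X)=\mathcal E(T_X\omega_\varepsilon)$ satisfies
$$\|\varphi-F\|_{C^2(\mathcal G)}\le C\varepsilon L^9,\tag{6.1}$$
and $\varphi$ attains its maximum at $X_\varepsilon$.

### Proof of Theorem 1(ii)

Let $\zeta\in\mathcal R_\varepsilon$ have deficit $\mathfrak d$. Since $\operatorname{dist}(\zeta)\le2$, we may assume $\mathfrak d\le L^{-4}$. Take $\zeta'=T_X\sigma$ from Lemma 7, with $\sigma$ centred. In (S) and (P), translate so that $X$ and $X_\varepsilon$ have the same height.

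Testing (5.1) with $\omega_0$ gives $E_*\ge F_*-C\varepsilon L^9$. Also $\mathcal E(\zeta')\le F(X)+C\varepsilon L^9$ by (F3). Therefore $X\in\mathcal K$, and likewise $X_\varepsilon\in\mathcal K$.

Join these two points by a segment in position coordinates. Lemma 9 and (6.1) give
$$\varphi(X_\varepsilon)-\varphi(X)\ge cL^{-2}|X-X_\varepsilon|^2 .$$
Next,
$$J_X(\omega_\varepsilon)-J_X(\sigma)=J_{X_\varepsilon}(\omega_\varepsilon)-J_{X_\varepsilon}(\sigma)+\iint(e_X-e_{X_\varepsilon})\,(\omega_\varepsilon-\sigma)(y)\,(\omega_\varepsilon+\sigma)(y').$$
By (2.3), and by (5.2) along the segment, this is at least
$$c\|\omega_\varepsilon-\sigma\|_1^2-C\varepsilon L^9|X-X_\varepsilon|\,\|\omega_\varepsilon-\sigma\|_1 .$$
Since $\varepsilon L^{10}\to0$, the mixed term can be absorbed:
$$\begin{aligned}\mathfrak d&\ge\varphi(X_\varepsilon)-\varphi(X)+R\big(J_X(\omega_\varepsilon)-J_X(\sigma)\big)\\&\ge c\big(L^{-2}|X-X_\varepsilon|^2+\|\omega_\varepsilon-\sigma\|_1^2\big).\end{aligned}$$

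The $X$-derivatives of $\Phi_X^{-1}$ are $O(1/\varepsilon)$ on $\Phi_X(\mathbb B)$, and $\omega_\varepsilon$ has uniformly bounded total variation. Thus
$$\|T_X\omega_\varepsilon-T_{X_\varepsilon}\omega_\varepsilon\|_{L^1(\nu)}\le C|X-X_\varepsilon|/\varepsilon.$$
Altogether,
$$\operatorname{dist}(\zeta)\le2\mathfrak d+\|\sigma-\omega_\varepsilon\|_1+C|X-X_\varepsilon|/\varepsilon\le C\varepsilon^{-1}L\sqrt{\mathfrak d}.$$

### Proof of Theorem 1(i) and (iii)

Uniqueness follows from (ii). In (S) and (P), normalize $\int z\zeta_\varepsilon\,d\nu=0$. In every case, reflection in $z=0$ preserves the normalized problem. Hence $\zeta_\varepsilon$ is even and $X_\varepsilon=(R_\varepsilon,0)$.

Let $\Psi=2k\zeta_\varepsilon-wLV$. On $\mathbb B$, we have $\Psi\circ\Phi_{X_\varepsilon}=2R_\varepsilon\psi+\text{const}$, with $\psi$ as in Proposition 4. So the level sets of $\Psi$ meet the core in null sets. Applying (F2) in $D$, every superlevel set of $\zeta_\varepsilon$ is a strict superlevel set of $\Psi$. Thus $\zeta_\varepsilon=f(\Psi)$ with $f$ bounded and nondecreasing. The field $\zeta_\varepsilon\nabla^\perp\Psi=\nabla^\perp\int_0^\Psi f$ is then divergence free, which is the steady vorticity equation.

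Part (iii) follows from Proposition 4 and Lemma 6, because
$$\Phi_X(y)=X+\varepsilon R^{-1/2}(y+O(\varepsilon))\quad\text{in }C^1(\mathbb B).$$

### Proof of Theorem 1(iv)

The set $\mathcal G$ is open, so $\nabla\varphi(X_\varepsilon)=0$. By (6.1), $F_R(R_\varepsilon,0)=O(\varepsilon L^9)$. Hence
$$L\,\Gamma_r(R_\varepsilon,0)+H_R(R_\varepsilon,0)=O(1).$$
Here we may evaluate $\Gamma$ with $w_0$ in place of $w$. At an interior maximum, nondegeneracy gives $R_\varepsilon=r_*+O(1/L)$.

In the wall regime, $\delta_\varepsilon=|R_\varepsilon-1|\to0$. Lemma 5(c)–(e) gives $|H_R|\sim1/\delta_\varepsilon$, so
$$L\,\delta_\varepsilon\,|\Gamma_r(R_\varepsilon,0)|\to1 .$$
Finally:

- in (P), $\Gamma_r=1-w_0+w_0\delta_\varepsilon$;
- in (E), $\Gamma_r=1-\frac32w_0(1+\delta_\varepsilon^2)+O(\delta_\varepsilon^3)$;
- in (B) and (C), $\Gamma_r=1$.

Since the core has diameter $O(\varepsilon)$, the table follows. ∎

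As a check on the constants, in (S) the equation $F_R=O(\varepsilon L^9)$ reads
$$\frac{wL}{4\pi}=\frac1{4\pi R_\varepsilon}\Big(\log\frac{8R_\varepsilon^{3/2}}\varepsilon-\frac12+j_0\Big)+O(\varepsilon L^9).$$
For a patch with $a=1$, we have $j_0=1/4$ and core radius $\varepsilon/\sqrt{R_\varepsilon}$. This is the Kelvin–Hicks formula.

### Proof of Corollary 2

Choose $I$ so that its interior contains all the relevant values of $1/R$, with $I\subset(1,\infty)$ in (P). Fix $\varepsilon$.

The maximizer for a parameter $w'$ has deficit at most $CL|w-w'|$ for the parameter $w$. Theorem 1(ii) and the uniform bound for $r$ on the supports show that $w\mapsto R_\varepsilon(w)$ is continuous. Moreover, $R_\varepsilon(w)=1/w+o(1)$ uniformly on $I$. So for small $\varepsilon$, some $w\in I$ has $R_\varepsilon(w)=R$.

On the constraint set, $\mathcal E$ equals twice the kinetic energy minus a constant. Its global maximizer lies in that set, so Theorem 1(i) gives the claim. ∎

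### Proof of Corollary 3

Constants may now depend on $\varepsilon$ and $\Lambda$. If $\tau=0$, the claim follows from (ii). We may therefore assume that $\tau$ is positive and small.

By Lemma 5(a) and symmetry,
$$k(x,x')\le Cb(r')+r'\log^+\frac1{(1+r')|x-x'|}.$$
Hence $\|k\xi\|_\infty$ is bounded in terms of $\|\xi\|_\infty$ and $\int(1+r^2)|\xi|\,d\nu$. On sets where these two quantities are bounded, the kinetic energy is therefore Lipschitz in $L^1(\nu)$. In particular,
$$\mathcal E(\zeta(t))=\mathcal E(\zeta(0))\ge E_*-C\tau.$$
As in (4.2), $k\zeta(t)\le Cb(r)$. In (S) and (E), $V$ grows quadratically, so this energy bound gives $\int r^2\zeta(t)\,d\nu\le C$. In the other cases $r$ is bounded anyway.

Transport $\zeta_\varepsilon$ by the flow of $\zeta$ up to time $t$. The result is equimeasurable with $\zeta_\varepsilon$ and lies within $\tau$ of $\zeta(t)$ in $L^1(\nu)$. Its part in $\{r>\tau^{-1/4}\}$ has mass at most $C\tau^{1/2}$. Rearrange that part into an unoccupied subset of $D\cap\{r<r_*+1\}$.

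Since $0\le V\le r^2/2$, the resulting $\xi\in\mathcal R_\varepsilon$ satisfies
$$\|\xi-\zeta(t)\|_{L^1(\nu)}\le C\tau^{1/2},\qquad\int V\xi\,d\nu\le\int V\zeta(t)\,d\nu+C\tau^{1/2}.$$
Thus $\mathcal E(\xi)\ge E_*-C\tau^{1/2}$. Theorem 1(ii) gives $\operatorname{dist}(\xi)\le C\tau^{1/4}$, and the corollary follows. ∎
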